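# Monotonicity in half-spaces and symmetry in slabs for −Δu = f(u) with f(0) < 0, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be locally Lipschitz with $f(0)<0$, and let $u\ge0$ solve $-\Delta u=f(u)$ in a half-space of $\mathbb R^N$ with zero Dirichlet data. We prove, for every $N\ge2$, that $u$ is either strictly increasing in the normal direction or one-dimensional and periodic. If $f$ is globally Lipschitz, nothing further is assumed on $u$. Otherwise we assume that $u$ is bounded on finite strips, and only within an arbitrarily thin cone around one vertical hyperplane. The corresponding theorem in slabs answers a question of Berestycki, Caffarelli and Nirenberg. For general $f$, both results were known only for $N=2$. We deduce that bounded solutions in $\mathbb R^3_+$ are one-dimensional when $f(0)<0$.

## 1. Introduction

Let $N\ge2$ and $n=N-1$. We write points of $\mathbb R^N$ as $(x,y)$, with $x=(x_1,z)\in\mathbb R\times\mathbb R^{N-2}$. Put
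$$S_h=\mathbb R^n\times(0,h),\qquad u_\lambda(x,y)=u(x,2\lambda-y).$$
For $H\in(0,\infty]$ we consider solutions $u\in C^2(S_H)\cap C(\mathbb R^n\times[0,H))$ of
$$-\Delta u=f(u),\quad u\ge0\quad\text{in }S_H,\qquad u(\cdot,0)=0, \tag{1}$$
where $f$ is locally Lipschitz on $[0,\infty)$. The half-space is the case $H=\infty$.

### Known results

When $f(0)\ge0$, positive solutions in the half-space are increasing in $y$ in every dimension, provided that $f$ is globally Lipschitz or $u$ is bounded on finite strips. This is due to Dancer [7], Berestycki, Caffarelli and Nirenberg [2, 3], and Farina [9]. Sciunzi and Vuono [16] recently showed that boundedness on the sets $\{|x_1|\le R,\ y\le R\}$ suffices when $f(t)/t$ has a finite nonnegative limit at $0$.

When $f(0)<0$, the strong maximum principle and Hopf's lemma fail for $u$. There are also non-monotone solutions, such as $1-\cos y$ for $f(u)=u-1$. The following was known.

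* For $N=2$, monotonicity of positive solutions was proved in [3] for Lipschitz $f$. Farina and Sciunzi [10] proved that every nonnegative solution in a half-plane is either monotone or one-dimensional and periodic. They also proved symmetry in planar strips, which answers for $N=2$ a question in [2, p. 486].
* For $N\ge3$ there are partial results [5, 8, 10, 11]. In particular, $1-\cos y$ is the only solution for $f(u)=u-1$. Farina and Soave [11] proved this for $N\le3$ and solutions bounded on strips, and Cortázar, Elgueta and García-Melián [5] proved it in general. For general $f$, monotonicity has remained open; see the introduction of [14].
* Bounded positive solutions are one-dimensional if $N=2$, and if $N=3$, $f\in C^1$ and $f(0)\ge0$ [3]. See [12] for weaker regularity assumptions.

### New results

From now on $f(0)<0$. Let $P$ solve
$$-P''=f(P),\qquad P(0)=P'(0)=0.$$
If $P$ has a first positive zero $T$, then $P'(T)=0$ by conservation of energy, and $P$ is even, nonnegative and $T$-periodic. Otherwise put $T=\infty$.

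We assume **one** of the following conditions.

**(L)** $f$ is globally Lipschitz.

**(B)** For some $\varepsilon>0$, the function $u$ is bounded on $\Gamma\times[0,h]$ for every $h<H$, where $\Gamma=\{(x_1,z):|x_1|\le\varepsilon|z|\}$.

Condition (B) holds if $u$ is bounded on finite strips. It always holds for $N=2$, where $\Gamma=\{0\}$.

**Theorem 1.** *Let $N\ge2$, let $f$ be locally Lipschitz with $f(0)<0$, and let $u$ solve (1). Assume (L) or (B). Then exactly one of the following holds.*

*(i) $u>0$ in $S_H$, $\ u_y>0$ in $S_{H/2}$, and $u<u_\lambda$ in $S_\lambda$ for all $0<\lambda<H/2$.*

*(ii) $T<H$ and $u(x,y)=P(y)$.*

*In particular, in the half-space, either $u_y>0$ everywhere or $u$ is the periodic solution $P(y)$.*

**Corollary 2 (slabs).** *Let $N$ and $f$ be as in Theorem 1. Let $u\in C(\overline{S_{2b}})$ solve (1) with $H=2b<\infty$ and $u(\cdot,2b)=0$. Assume (L), or that $u$ is bounded on $\Gamma\times[0,2b]$. Then $u(x,y)=u(x,2b-y)$. Moreover, either $u>0$ and $u_y>0$ in $S_b$, or $u=P(y)$ and $2b=mT$ for an integer $m\ge2$.*

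**Corollary 3.** *Let $f$ be as in Theorem 1, and let $u$ be a bounded solution of (1) in the half-space.*

*(a) If $N=3$, then $u$ depends only on $y$.*

*(b) If $N\ge 2$ is arbitrary and $f$ is convex and $C^2$ on $(0,\infty)$, then $T<\infty$ and $u=P(y)$.*

Part (a) covers the case $f(0)<0$ excluded from the three-dimensional theorem of [3]. Part (b) applies, for example, to $f(u)=u^p-1$ for all $p\ge1$.

### Method

We use the idea of Sciunzi and Vuono [16]. The planar rotating-line method of [3, 6, 10] can be run in wedges (triangle) $\times\,\mathbb R^{N-2}$, because translates of $u$, divided by their size at one point, are compact by Harnack's inequality.

For $f(0)<0$ there is a new obstruction. Translates of $u$ might converge to $P$, and the planes would then stop at height $T/2$. Our main step, Proposition 9, shows that this happens only if $u=P$.

To prove it, we apply the same normalisation to the two differences $u-P$ and $u_{T/2}-u$. Where $u$ is close to $P$, the first must grow exponentially along some horizontal path, while the second grows at most subexponentially. Following the path, we reach a point where $u$ is almost symmetric but far from $P$. This contradicts unique continuation.

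For $N\ge3$, condition (B) is stronger than the directional boundedness used in [16] for $f(0)=0$. The cone is needed to contain the path. We do not know whether it can be removed.

## 2. Preliminaries

We use the standard elliptic estimates, Harnack's inequality, the strong maximum principle and Hopf's lemma [13]. In particular, $u$ is locally $C^{2,\alpha}$ up to $\{y=0\}$. Solutions of linear equations with bounded coefficients are understood in $W^{2,s}_{\rm loc}$ for all $s<\infty$.

We also use classical unique continuation for $\Delta+c$ with $c\in L^\infty_{\rm loc}$: a solution in a connected open set that vanishes on a nonempty open subset is zero. Extending by zero across $\{y=0\}$ gives the following.

**(UC)** *Let $\phi\in C^1(\mathbb R^n\times[0,h))$ solve $\Delta\phi+c\phi=0$ in $S_h$, with $c$ locally bounded on $\mathbb R^n\times[0,h)$. If $\phi=\phi_y=0$ on $\{y=0\}$, then $\phi\equiv0$.*

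### Normalised translates

Under (L), define $\Gamma$ with $\varepsilon=1$. Let $\rho(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Gamma)$. Then $\rho(0,z)=c_\varepsilon|z|$ with $c_\varepsilon>0$. Call a sequence $\xi_k\in\mathbb R^n$ *admissible* if it is bounded or if $\rho(\xi_k)\to\infty$. Fix $y_0\in(0,H)$ and set
$$M(\xi)=1+u(\xi,y_0),\qquad v^\xi(x,y)=\frac{u(\xi+x,y)}{M(\xi)}.$$

**Lemma 4.** *Let $\xi_k$ be admissible. Along a subsequence, $v^{\xi_k}\to v$ in $C^2_{\rm loc}(\mathbb R^n\times[0,H))$, where $v\ge0$, $v(\cdot,0)=0$, and $-\Delta v=g(v)$ for a locally Lipschitz function $g$. One of the following holds.*

*(I) $M(\xi_k)\to M_\infty<\infty$ and $g(t)=f(M_\infty t)/M_\infty$. In particular, $g(0)<0$.*

*(II) $M(\xi_k)\to\infty$, $\ v>0$ in $S_H$, and $v_y(\cdot,0)>0$.*

*Moreover, on each set $\{|x_1|\le R,\ 0\le y\le h\}$ with $h<H$ we have $u\le Ce^{C|z|}$, and $f$ is Lipschitz on the range of $u$ over this set.*

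*Proof.* Under (B), the functions $u(\xi_k+\cdot,\cdot)$ are locally uniformly bounded. The last assertion holds because $\{|x_1|\le R\}\setminus\Gamma$ is a bounded subset of $\mathbb R^n$.

Under (L), we have $|\Delta(1+u)|\le L(1+u)$ for some $L$. Harnack's inequality along a chain of $O(1+|\log y|)$ balls gives
$$v^\xi(x,y)\le Cy^{-\beta}\qquad(|x|\le R,\ 0<y\le h<H),$$
with $C,\beta>0$ independent of $\xi$. Thus $v^\xi$ is bounded in $L^s(B_R\times(0,h))$ for $s=1/(2\beta)$. Also $\Delta v^\xi+Lv^\xi\ge-L$ and $v^\xi(\cdot,0)=0$. The local maximum principle [13, Theorems 9.20 and 9.26], which holds for every exponent $s>0$, now bounds $v^\xi$ on compact subsets of $\mathbb R^n\times[0,H)$, uniformly in $\xi$. In particular $M(\xi')\le CM(\xi)$ for $|\xi-\xi'|\le1$. This gives the exponential bound.

In both cases $-\Delta v^{\xi_k}=g_k(v^{\xi_k})$, where $g_k(t)=f(M(\xi_k)t)/M(\xi_k)$. The $g_k$ are uniformly bounded and uniformly Lipschitz on bounded intervals. Convergence follows from the $W^{2,s}$ and Schauder estimates.

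If $M(\xi_k)\to\infty$, then $g(0)=0$ and $v(0,y_0)=1$. The strong maximum principle and Hopf's lemma then give (II). ∎

Let $\mathcal K$ be the closure of $\{v^{(0,z)}:z\in\mathbb R^{N-2}\}$ in $C^2_{\rm loc}(\mathbb R^n\times[0,H))$. Every sequence $(0,z_k)$ has an admissible subsequence. Hence $\mathcal K$ is compact, and each of its elements is of type (I) or (II).

### Narrow cylinders

The next lemma is standard.

**Lemma 5.** *Given $L,\gamma\ge0$, there is $m_0>0$ with the following property. Let $\omega$ be a bounded open subset of the $(x_1,y)$-plane with $|\omega|<m_0$, and let $D=\omega\times\mathbb R^{N-2}$. Suppose that $w\in C^2(\overline D)$ satisfies $|\Delta w|\le L|w|$ and $|w|\le Ce^{\gamma|z|}$ in $D$, and $w\ge0$ on $\partial D$. Then $w\ge0$ in $D$.*

*Proof.* Test with $\zeta^2w^-$, where $\zeta=\zeta(z)$ is Lipschitz with compact support. Poincaré's inequality on the slices gives
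$$\frac{\pi}{|\omega|}\int_D\zeta^2(w^-)^2\le\int_D|\nabla(\zeta w^-)|^2\le\int_D(L\zeta^2+|\nabla\zeta|^2)(w^-)^2.$$
Take $\zeta=(e^{-(\gamma+1)|z|}-t)^+$ and let $t\downarrow0$. It follows that $w^-=0$ if $\pi/|\omega|>L+(\gamma+1)^2$. ∎

### Linearisation

Fix a locally bounded Borel representative of $f'$. The next lemma lets us linearise at $P$ without assuming $f\in C^1$.

**Lemma 6.** *Suppose that $T<\infty$, and that $U_k,V_k\ge0$ both converge to $P(y)$ in $C^1_{\rm loc}(S_h)$. Put*
$$c_k=\int_0^1f'(tU_k+(1-t)V_k)\,dt.$$
*Then $f(U_k)-f(V_k)=c_k(U_k-V_k)$, the $c_k$ are locally uniformly bounded, and $c_k\to f'(P)$ in $L^1_{\rm loc}(S_h)$.*

*Proof.* Only the convergence needs proof. The zeros of $P'$ are isolated, so it suffices to work in a compact box $Q$ on which $P'\ne0$.

For large $k$, the functions $Z=tU_k+(1-t)V_k$, $0\le t\le1$, and $Z=P$ satisfy $|Z_y|\ge c>0$ on $Q$. They take values in a fixed compact interval $I$. Changing variables on vertical lines gives
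$$\int_Q|F(Z)|\le C\|F\|_{L^1(I)}$$
for every Borel function $F$. Apply this with $F=f'-F_0$, where $F_0$ is continuous. Since $F_0(Z)\to F_0(P)$ uniformly, we obtain
$$\limsup_k\|c_k-f'(P)\|_{L^1(Q)}\le2C\|f'-F_0\|_{L^1(I)}.$$
The right side can be made arbitrarily small. ∎

## 3. Two linear lemmas

In this section $q\in L^\infty(0,\lambda)$, and we assume that there is a function $p$ with
$$p''+qp=0,\qquad p>0\ \text{ in }(0,\lambda),\qquad p(0)=p(\lambda)=0. \tag{2}$$
Then $p'(0)>0>p'(\lambda)$, and the first Dirichlet eigenvalue of $-d^2/dy^2-q$ on $(0,\lambda)$ is zero.

**Lemma 7.** *Let $\phi\in C^1(\overline{S_\lambda})$ solve $\Delta\phi+q(y)\phi=0$ in $S_\lambda$, with $\phi$ and $\nabla\phi$ bounded. Suppose that*
$$\phi(\cdot,0)=0,\qquad\phi_y(\cdot,0)\ge0,\qquad\phi_y(\cdot,\lambda)\ge0.$$
*Then $\phi_y(\cdot,0)\equiv0$.*

*Proof.* We construct an integrable solution $\Psi$ of the same equation with
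$$\Psi(\cdot,\lambda)>0,\qquad\Psi_y(\cdot,\lambda)=0,\qquad\Psi(\cdot,0)<0. \tag{3}$$

Let $r_0$ solve $r_0''+qr_0=0$ with $r_0(\lambda)=1$ and $r_0'(\lambda)=0$. The Wronskian of $r_0$ and $p$ is constant, so $r_0(0)p'(0)=p'(\lambda)$. Hence $r_0(0)<0$.

For $j\ge1$, let $r_j$ solve
$$r_j''+qr_j=r_{j-1},\qquad r_j(\lambda)=r_j'(\lambda)=0.$$
By variation of constants, $r_j(y)=\int_y^\lambda G(y,t)r_{j-1}(t)\,dt$, where $|G(y,t)|\le C_0(t-y)$ and $|G_y|\le C_0$. We may assume $|r_0|\le C_0$. By induction,
$$|r_j(y)|\le C_0^{j+1}\frac{(\lambda-y)^{2j}}{(2j)!}.$$
The integral formula and the equation then give
$$\|r_j\|_{W^{2,\infty}(0,\lambda)}\le \frac{C_1^{j+1}}{(2j)!}. \tag{4}$$

For $\eta>0$ put $\chi(x)=\prod_{i=1}^n(1+\eta^2x_i^2)^{-1}$, which is integrable on $\mathbb R^n$. If $t\in\mathbb R$ and $\zeta\in\mathbb C$ with $|\zeta|\le\frac12$, then
$$|1+(t+\zeta)^2|=|t+\zeta+i|\,|t+\zeta-i|\ge\tfrac14(1+t^2).$$
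Cauchy's estimates therefore give
$$|\partial^\alpha\chi|\le4^n\alpha!\,(2\eta)^{|\alpha|}\chi,\qquad|\Delta^j\chi|\le4^n(4n\eta^2)^j(2j)!\,\chi. \tag{5}$$

Define
$$\Psi(x,y)=\sum_{j\ge0}r_j(y)\,(-\Delta_x)^j\chi(x).$$
By (4) and (5), for small $\eta$ this series and its derivatives up to order two converge absolutely and are bounded by $C\chi(x)$. The recursion for $r_j$ gives $\Psi_{yy}+q\Psi=-\Delta_x\Psi$. Moreover,
$$\Psi(\cdot,\lambda)=\chi,\qquad\Psi_y(\cdot,\lambda)=0,\qquad|\Psi(\cdot,0)-r_0(0)\chi|\le C\eta^2\chi,$$
with $C$ independent of small $\eta$. So (3) holds once $\eta$ is small enough.

The vector field $\Psi\nabla\phi-\phi\nabla\Psi$ is continuous on $\overline{S_\lambda}$, divergence-free, and bounded by $C\chi$. Integrating against cut-off functions in $x$ that tend to $1$, we obtain
$$\int_{\mathbb R^n}\Psi(x,\lambda)\phi_y(x,\lambda)\,dx=\int_{\mathbb R^n}\Psi(x,0)\phi_y(x,0)\,dx.$$
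The left integrand is nonnegative and the right one is nonpositive. Hence both vanish identically. ∎

**Lemma 8.** *For every $\eta>0$ there is $C_\eta$ such that every positive solution of $\Delta W+q(y)W=0$ in the open slab $S_\lambda$ satisfies*
$$W(x,\lambda/2)\le C_\eta\, e^{\eta|x-x'|}\,W(x',\lambda/2)\qquad\text{for all }x,x'\in\mathbb R^n.$$

No boundary condition is imposed on $W$.

*Proof.* The first Dirichlet eigenvalue $\kappa$ of $-d^2/dy^2-q$ on $I=(t,\lambda-t)$ tends to $0$ as $t\downarrow0$. Fix $t\in(0,\lambda/2)$ with $\kappa\le\eta^2/2$, and let $\varphi>0$ be a corresponding eigenfunction. The function $A(x)=\int_IW(x,y)\varphi(y)\,dy$ satisfies
$$\Delta A=\kappa A+\big[W\varphi'\big]_{y=t}^{y=\lambda-t}\le\tfrac12\eta^2A.$$

Let $r=2n/\eta$. By Harnack's inequality, $A(x)$ is comparable to $W(x,\lambda/2)$, and $A\ge cA(0)$ on $\overline B_r$. The constants are independent of $W$ and $x$.

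The function $E=e^{-\eta|x|}$ satisfies $\Delta E\ge\frac12\eta^2E$ for $|x|\ge r$ and tends to $0$ at infinity. The maximum principle outside $B_r$ gives $A(x)\ge cA(0)e^{-\eta|x|}$ for all $x$. Since any point can serve as the origin, the lemma follows. ∎

## 4. The periodic solution is isolated

**Proposition 9.** *Under the hypotheses of Theorem 1, let $0<\lambda<H/2$, and suppose that $u\le u_\mu$ in $S_\mu$ for all $\mu\in(0,\lambda]$. If some $v\in\mathcal K$ satisfies $v=v_\lambda$ in $S_\lambda$, then $T=2\lambda$ and $u=P(y)$.*

*Proof.* The hypothesis gives $u_y\ge0$ on $\overline{S_\lambda}$. Put
$$w=u_\lambda-u\ge0\quad\text{in }S_\lambda,\qquad a(x)=w(x,\lambda/2).$$

**Step 1. Almost symmetric translates are close to $P$.** *Suppose that $\xi_k$ is admissible and $a(\xi_k)/M(\xi_k)\to0$. Then $T=2\lambda$, $\ P'>0$ on $(0,\lambda)$, and*
$$u(\xi_k+\cdot,\cdot)\to P\quad\text{in }C^2_{\rm loc}(\mathbb R^n\times[0,H)).$$
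*In particular, $a(\xi_k)\to0$.*

Here unique continuation is used as in [10]. Let $v$ be a subsequential limit given by Lemma 4. The function $v_\lambda-v$ is nonnegative in $S_\lambda$ and vanishes at $(0,\lambda/2)$. By the strong maximum principle it vanishes identically. Thus $v(\cdot,2\lambda)=0$, which excludes type (II). So $U=M_\infty v$ solves (1).

Since $2\lambda<H$, the points $(x,2\lambda)$ are interior minima of $U$. Hence $U_y(\cdot,2\lambda)=0$, and by symmetry $U_y(\cdot,0)=0$. Applying (UC) to $U(\xi+\cdot,\cdot)-U$ for each $\xi$ shows that $U$ is independent of $x$. Therefore $U=P$.

It follows that $P$ is symmetric about $\lambda$ and nondecreasing on $[0,\lambda]$. Since $P''(0)>0$, we get $T=2\lambda$. At a zero of $P'$ in $(0,\lambda)$ we would also have $P''=0$, and $P$ would be constant by ODE uniqueness. So $P'>0$ there. Every subsequence of the translates has a further subsequence with limit $P$, so the whole sequence converges. This proves Step 1.

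By assumption, Step 1 applies to some admissible sequence $(0,z_k)$. Hence $T=2\lambda$, and (2) holds with $q=f'(P)$ and $p=P'$. Also
$$a(0,z_k)\to0. \tag{6}$$

If $a$ vanishes at some point, Step 1 with a constant sequence gives $u=P$. **We therefore assume that $a>0$ everywhere and derive a contradiction.** Then $w>0$ in $S_\lambda$, and (6) forces $N\ge3$ and $|z_k|\to\infty$.

Define
$$d(x)=\max_{0\le y\le3\lambda/2}|u(x,y)-P(y)|.$$
Since $P(\lambda/2)=P(3\lambda/2)$, we have
$$0<a\le2d. \tag{7}$$
Call $\xi\in\mathbb R^n$ *$\delta$-good* if $a(\xi)\le\delta$ and $\rho(\xi)\ge1/\delta$. Since $M\ge1$, Step 1 applies to any sequence in which $\xi_k$ is $(1/k)$-good. In particular, for small $\delta$,
$$d(\xi)\le1\quad\text{for every $\delta$-good }\xi. \tag{8}$$

**Step 2. The function $a$ grows slowly.** *For every $\eta>0$ and every sufficiently large $R$, there is $\delta>0$ such that*
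$$\max_{\overline B_R(\xi)}a\le e^{\eta R}a(\xi)\quad\text{for every $\delta$-good }\xi. \tag{9}$$

Take any $R$ with $C_{\eta/2}<e^{\eta R/2}$, where $C_{\eta/2}$ comes from Lemma 8. Suppose that the inequality in (9) fails at $(1/k)$-good points $\xi_k$. The positive functions
$$W_k=\frac{w(\xi_k+\cdot,\cdot)}{a(\xi_k)}$$
solve $\Delta W_k+c_kW_k=0$ in $S_\lambda$, and $W_k(0,\lambda/2)=1$. By Step 1 and Lemma 6, the $c_k$ are locally uniformly bounded and tend to $q$ in $L^1_{\rm loc}$.

By Harnack's inequality and elliptic estimates, a subsequence converges locally uniformly to a positive solution of $\Delta W+qW=0$. It satisfies $W(0,\lambda/2)=1$ and $\max_{\overline B_R}W(\cdot,\lambda/2)\ge e^{\eta R}$. This contradicts Lemma 8.

**Step 3. The function $d$ doubles within a fixed distance.** *There are $R_0,\delta>0$ such that*
$$\max_{\overline B_{R_0}(\xi)}d\ge2d(\xi)\quad\text{for every $\delta$-good }\xi. \tag{10}$$

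Otherwise there are $(1/k)$-good points $\xi_k$ with $d\le2d(\xi_k)$ on $B_k(\xi_k)$. Set
$$\phi_k(x,y)=\frac{u(\xi_k+x,y)-P(y)}{d(\xi_k)}.$$
Then $|\phi_k|\le2$ on $B_k\times[0,3\lambda/2]$. For $0<y<\lambda$, the symmetry of $P$ gives
$$\phi_k(x,2\lambda-y)=\phi_k(x,y)+\frac{w(\xi_k+x,y)}{d(\xi_k)}.$$
By (7), the last term is at most $2$ at $(0,\lambda/2)$. By Harnack's inequality, as in Step 2, it is locally uniformly bounded in $S_\lambda$. Hence $\phi_k$ is locally uniformly bounded in $\mathbb R^n\times[0,2\lambda)$.

Each $\phi_k$ vanishes on $\{y=0\}$. By Step 1, it solves a linear equation $\Delta\phi_k+c_k\phi_k=0$ whose coefficient is locally uniformly bounded up to that boundary. By elliptic estimates and Lemma 6, a subsequence converges in $C^1_{\rm loc}(\mathbb R^n\times[0,2\lambda))$ to a solution of
$$\Delta\phi+f'(P)\phi=0\quad\text{in }S_{2\lambda},\qquad\phi(\cdot,0)=0,$$
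with
$$\max_{0\le y\le3\lambda/2}|\phi(0,y)|=1. \tag{11}$$
We have $|\phi|\le2$ in $S_{3\lambda/2}$, so $\nabla\phi$ is bounded in $S_\lambda$.

Now $P'(0)=P'(\lambda)=0$, while $u_y\ge0$ at $y=0$ and at $y=\lambda$. Hence $\phi_y(\cdot,0)\ge0$ and $\phi_y(\cdot,\lambda)\ge0$. Lemma 7 gives $\phi_y(\cdot,0)=0$, and (UC) gives $\phi\equiv0$ in $S_{2\lambda}$. This contradicts (11).

**Step 4. A lower bound along the axis of the cone.** *For every $\eta>0$ there is $c>0$ such that $a(0,z)\ge ce^{-\eta|z|}$ for all $z$.*

Take $R$ and $\delta$ as in Step 2, and let $R_1=R+1/(c_\varepsilon\delta)$. If $|z|\ge R_1$, then either $a(0,z)>\delta$ or $(0,z)$ is $\delta$-good. Therefore
$$a(0,z)\ge\min\Big\{\delta,\ e^{-\eta R}\,a\big(0,\,z-Rz/|z|\big)\Big\}.$$
The claim follows by induction, with $c=\min\{\delta,\ \min_{|z|\le R_1}a(0,z)\}$.

In particular, the sequence in (6) satisfies
$$\log\frac1{a(0,z_k)}=o(|z_k|). \tag{12}$$

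**Step 5. The contradiction.** Take $R_0$ from Step 3, and define $\eta$ by $e^{2\eta R_0}=2$. Fix an integer $m\ge1$ so large that Step 2 applies with $R=mR_0$. Put $K=e^{\eta R}$, so that $K^2=2^m$. Fix $\delta$ so small that (8), (9) and (10) all hold.

Let $\xi^0=(0,z_k)$ and $a_0=a(\xi^0)$, with $k$ large. Let $J$ be the least positive integer such that $K^{2J}a_0>2$. By (6), for large $k$,
$$K^Ja_0\le K\sqrt{2a_0}\le\delta. \tag{13}$$
By (12), $JR=o(|z_k|)$. Since $\rho(\xi^0)=c_\varepsilon|z_k|$, for large $k$ we also have
$$\rho\ge1/\delta\quad\text{on }\overline B_{JR}(\xi^0). \tag{14}$$

Fix such a $k$. For $0\le i<mJ$, let $\xi^{i+1}$ be a maximum point of $d$ on $\overline B_{R_0}(\xi^i)$. All these points lie in $\overline B_{JR}(\xi^0)$.

We claim that, for $j=0,\dots,J$,
$$a(\xi^i)\le K^ja_0\quad\text{for all }i\le mj.$$
This is clear for $j=0$. If it holds for some $j<J$, then $\xi^{mj}$ is $\delta$-good by (13) and (14). The next $m$ points lie in $\overline B_R(\xi^{mj})$, so (9) gives the claim for $j+1$.

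Thus all of $\xi^0,\dots,\xi^{mJ}$ are $\delta$-good. By (8), (10) and (7),
$$1\ge d(\xi^{mJ})\ge2^{mJ}d(\xi^0)\ge\tfrac12K^{2J}a_0>1.$$
This contradiction proves the proposition. ∎

## 5. Rotating planes: proof of Theorem 1

The two alternatives exclude each other, because $P(T)=0$. Assume that (ii) fails. Define
$$\lambda_*=\sup\{\lambda\in[0,H/2):\ u\le u_\mu\text{ in }S_\mu\text{ for all }0<\mu\le\lambda\}.$$
The value $\lambda_*=0$ is allowed for the moment.

**Step 1. Strict inequalities on $\mathcal K$.** *Let $v\in\mathcal K$, $\ 0<\lambda\le\lambda_*$ and $\lambda<H/2$. Then, for all $x$,*
$$v(x,y)<v(x,2\lambda-y)\quad\text{for }0\le y<\lambda,\qquad v_y(x,\lambda)>0. \tag{15}$$

By continuity, $W=v_\lambda-v\ge0$ in $S_\lambda$. Since (ii) fails, Proposition 9 shows that $W\not\equiv0$. Hence $W>0$ in $S_\lambda$, and Hopf's lemma gives $v_y(\cdot,\lambda)>0$.

Suppose that $W(x,0)=0$ for some $x$. Then $v(x,2\lambda)=0$, so $v_y(x,2\lambda)=0$. Hopf's lemma for $W$ gives
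$$0<W_y(x,0)=-v_y(x,0)\le0,$$
which is impossible. This proves (15).

Since $u/M(0)\in\mathcal K$, alternative (i) follows from (15) if $\lambda_*=H/2$. So suppose that $\lambda_*<H/2$.

For $|\theta|<\pi/2$ and $h>0$, define, at the point $X=(x_1,z,y)$,
$$\nu_\theta=(\sin\theta,0,\cos\theta),\qquad\ell_{\theta,h}(X)=(h-y)\cos\theta-x_1\sin\theta,$$
$$\sigma_{\theta,h}(X)=X+2\ell_{\theta,h}(X)\,\nu_\theta.$$
The map $\sigma_{\theta,h}$ is the reflection in the hyperplane $\{\ell_{\theta,h}=0\}$. It commutes with translations in $z$.

**Step 2. The vertical side of the wedge.** *There is $\tau\in(0,1)$ with $\bar h:=\lambda_*+\tau<H/2$ such that*
$$v(0,y)<v(\sigma_{\theta,h}(0,y))\quad\text{for all }v\in\mathcal K,\ \ |\theta|\le\tau,\ \ 0\le y<h\le\bar h. \tag{16}$$

Otherwise there are $v_k\in\mathcal K$, $\theta_k\to0$ and $0\le y_k<h_k\le\lambda_*+o(1)$ for which the inequality fails. Passing to a subsequence, we may assume that $v_k\to v\in\mathcal K$, $y_k\to y$ and $h_k\to h$, with $0\le y\le h\le\lambda_*$.

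If $y<h$, then $v(0,y)\ge v(0,2h-y)$, contrary to (15). So $y=h$.

By the mean value theorem, there is a point $Y_k$ on the open segment from $(0,y_k)$ to its reflection such that
$$\partial_{\nu_{\theta_k}}v_k(Y_k)\le0. \tag{17}$$
These points lie in $S_H$ and converge to $(0,h)$. Thus $v_y(0,h)\le0$. By (15), this forces $h=0$, and then $v$ must be of type (I).

The equation on the boundary gives $v_{yy}(0,0)=-g(0)>0$. By $C^2$ convergence, for large $k$ we have $\partial_y\partial_{\nu_{\theta_k}}v_k>0$ in a fixed neighbourhood of the origin in $\{y\ge0\}$. On $\{y=0\}$,
$$\partial_{\nu_{\theta_k}}v_k=\cos\theta_k\,\partial_yv_k\ge0.$$
Integrating vertically up to $Y_k$ contradicts (17). This proves (16).

**Step 3. Sliding a tilted plane.** Fix $\theta$ with $0<|\theta|\le\tau$. For $0<h\le\bar h$, consider the triangle
$$\omega_h=\{(x_1,y):\ x_1\sin\theta>0,\ \ y>0,\ \ \ell_{\theta,h}>0\}.$$
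Put $D_h=\omega_h\times\mathbb R^{N-2}$ and $w^h=u\circ\sigma_{\theta,h}-u$. We claim that
$$w^h\ge0\quad\text{in }D_h\qquad\text{for all }0<h\le\bar h. \tag{18}$$

All the sets $\overline{D_h}$ and their reflections lie in a single set $\{|x_1|\le R,\ 0\le y\le2\bar h\}$, and $2\bar h<H$. By Lemma 4,
$$|\Delta w^h|\le L|w^h|,\qquad |w^h|\le Ce^{\gamma|z|}\qquad\text{in }D_h,$$
with constants independent of $h$. Let $m_0$ be the corresponding constant in Lemma 5.

We have $w^h\ge0$ on all three faces of $D_h$:

* On $\{\ell_{\theta,h}=0\}$ it vanishes.
* On $\{y=0\}$ it equals $u\circ\sigma_{\theta,h}\ge0$.
* On $\{x_1=0\}$ it is nonnegative by (16), applied to each $v^{(0,z)}$.

By Lemma 5, $w^h\ge0$ in $D_h$ for small $h$. Let $h_0\in(0,\bar h]$ be the supremum of those $h\le\bar h$ such that $w^{h'}\ge0$ in $D_{h'}$ for all $h'\le h$. By continuity, $w^{h_0}\ge0$ in $D_{h_0}$. Suppose that $h_0<\bar h$.

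For every $v\in\mathcal K$, passing to the limit gives $v\circ\sigma_{\theta,h_0}-v\ge0$ in $D_{h_0}$. By (16), this function is positive at the boundary point $(0,h_0/2)$. By the strong maximum principle, it is positive in $D_{h_0}$.

Choose a compact set $E\subset\omega_{h_0}$ with $|\omega_{h_0}\setminus E|<m_0/2$. Since $\mathcal K$ is compact, for all $h>h_0$ close to $h_0$ we have
$$v\circ\sigma_{\theta,h}-v>0\quad\text{on }E\times\{z=0\},\quad\text{for every }v\in\mathcal K.$$
Taking $v=v^{(0,z)}$ gives $w^h>0$ on $E\times\mathbb R^{N-2}$. For $h$ close to $h_0$ we also have $|\omega_h\setminus E|<m_0$. Lemma 5, applied to $\omega_h\setminus E$, then gives $w^h\ge0$ in all of $D_h$. This contradicts the definition of $h_0$ and proves (18).

**Step 4. Rotating back.** Fix $h\in(0,\bar h]$. A point of $S_h$ with $x_1\neq0$ belongs to $D_h$ for all sufficiently small $\theta$ of the same sign as $x_1$. Letting $\theta\to0^\pm$ in (18), and using continuity at $x_1=0$, we obtain $u\le u_h$ in $S_h$.

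Since $\bar h>\lambda_*$, this contradicts the definition of $\lambda_*$. Hence $\lambda_*=H/2$, and (i) holds. ∎

## 6. Proofs of the corollaries

### Proof of Corollary 2

Apply Theorem 1 with $H=2b$ to $u(x,y)$ and to $u(x,2b-y)$.

If (ii) holds for either function, then $P(2b)=0$. So $2b=mT$ with $m\ge2$, and $P(2b-y)=P(y)$. Thus $u=P$.

Otherwise (i) holds for both functions. Letting $\lambda\uparrow b$ gives $u\le u_b$ and $u_b\le u$ in $S_b$. The remaining assertions are part of (i). ∎

### Proof of Corollary 3

By Theorem 1, it suffices to treat the case in which $u>0$ and $u_y>0$ in the half-space. Once this is known, the arguments follow established lines: those of [3] for (a), and those of Chen, Lin and Zou [4] and Sirakov and Souplet [15] for (b).

**(a)** We use the following theorem of Berestycki, Caffarelli and Nirenberg [1], also stated in [3] and [11]:

> If $f$ is Lipschitz and $u$ is a bounded positive solution of (1) in the half-space with $f(\sup u)\le0$, then $u$ depends only on $y$.

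It therefore suffices to show that $f(\sup u)=0$.

As $t\to\infty$, the functions $u(\cdot,\cdot+t)$ converge in $C^2_{\rm loc}$ to a solution $\bar u(x)$ of $-\Delta\bar u=f(\bar u)$ in $\mathbb R^2$. It has bounded gradient, and $\sup\bar u=\sup u$.

Since $\nabla u\ne0$, the chain rule shows that each first derivative of $u$ solves $\Delta\psi+f'(u)\psi=0$. Since $u_y>0$, it follows that
$$\int f'(u)\zeta^2\le\int|\nabla\zeta|^2\qquad\text{for all }\zeta\in C_c^\infty(\mathbb R^3_+). \tag{19}$$

Take $\beta\in C_c^\infty(1,2)$ with $\int\beta^2=1$. Let $c\in L^\infty(\mathbb R^2)$ be a subsequential weak-$*$ limit of
$$c_k(x)=\frac1k\int f'(u(x,y))\,\beta(y/k)^2\,dy.$$
Using $k^{-1/2}\zeta(x)\beta(y/k)$ in (19) and letting $k\to\infty$ gives
$$Q(\zeta):=\int_{\mathbb R^2}\big(|\nabla\zeta|^2-c\zeta^2\big)\ge0$$
for all compactly supported $\zeta\in H^1(\mathbb R^2)$.

Let $e\in\mathbb R^2$ be a unit vector. Testing the equation for $\partial_eu$ with $k^{-1}\zeta(x)\beta(y/k)^2$ and letting $k\to\infty$ shows that the bounded function $\psi=\partial_e\bar u$ solves $\Delta\psi+c\psi=0$ in $\mathbb R^2$.

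Let $\zeta_R$ be logarithmic cut-off functions, with $\zeta_R=1$ on $B_R$ and $\int|\nabla\zeta_R|^2\to0$. Then
$$Q(\psi^+\zeta_R)=\int(\psi^+)^2|\nabla\zeta_R|^2\to0.$$
By the Cauchy–Schwarz inequality for the nonnegative form $Q$, the function $\psi^+$ is also a weak solution. So $\psi^+$ is either identically zero or everywhere positive. The same holds for $\psi^-$.

Thus each directional derivative of $\bar u$ either vanishes identically or never vanishes. Choosing $e\perp\nabla\bar u(0)$, we see that $\bar u$ is a monotone, possibly constant, function of one variable. The limits at $\pm\infty$ of a bounded monotone solution of $-\bar u''=f(\bar u)$ are zeros of $f$. Hence $f(\sup u)=0$.

**(b)** We show that $u_y>0$ is impossible. By Schauder estimates, $u$ has finite $C^{2,\alpha}$ norm on the closed half-space. Since $u_{yy}(\cdot,0)=-f(0)>0$, we have $u_{yy}>0$ in some strip $S_{y_1}$.

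Put $\psi=(1+y)u_y>0$ and $G=-u_{yy}/\psi$. In the interior $u\in W^{4,s}_{\rm loc}$ for all $s<\infty$, and
$$\Delta\psi=-f'(u)\psi+2u_{yy},\qquad\Delta u_{yy}=-f'(u)u_{yy}-f''(u)u_y^2.$$
Since $f''\ge0$, it follows that
$$\operatorname{div}(\psi^2\nabla G)\ge2\psi^2G^2.$$

Let $\zeta\in C_c^\infty(B_{2R})$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $B_R$ and $|\nabla\zeta|\le C/R$, where the balls are now in $\mathbb R^N$. Since $G^+=0$ in $S_{y_1}$, we may test with $(G^+)^N\zeta^{2N+4}$. Young's inequality gives
$$\int\psi^2(G^+\zeta^2)^{N+2}\le C\int\psi^2(G^+\zeta^2)^{N+1}|\nabla\zeta|^2,$$
where the integrals are over the half-space. By Hölder's inequality and the bound $\psi\le C(1+y)$,
$$\int\psi^2(G^+\zeta^2)^{N+2}\le C\int\psi^2|\nabla\zeta|^{2N+4}\le CR^{-N-2}\qquad(R\ge1).$$
Letting $R\to\infty$ gives $u_{yy}\ge0$. Together with $u_y>0$, this contradicts the boundedness of $u$. So alternative (ii) of Theorem 1 holds. ∎
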